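\documentclass[10pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Om}{\mathcal{O}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}[1]{\{#1\}}
\newcommand{\Lg}{L^2_\gamma(\Omega)}
\newcommand{\ua}{u^{\mathrm{a}}}
\DeclareMathOperator{\dv}{div}

\title{A short proof of the small-time global null controllability of the
Navier-Stokes equation with Navier slip-with-friction boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Coron, Marbach and Sueur proved that a viscous incompressible fluid obeying
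Navier slip-with-friction conditions, in a smooth bounded domain in 2D or 3D,
can be brought to rest from any state and in any time. Their control acts on a
part of the boundary which meets each of its connected components. We give a
shorter proof. The fluid is moved by a fast potential flow and then brought
back along the same path. After this round trip the boundary layer
automatically has zero mean. It therefore needs no control, and its decay can
be read from an explicit formula. The argument also removes the geometric
hypothesis: any open piece of the boundary is enough, and so is a force
supported in any small ball.
\end{abstract}

% =============================================================================
\section{Introduction}
% =============================================================================

\subsection{The fluid system}

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a smooth bounded connected domain
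with outer normal $n$, and let $\Gamma$ be a non-empty open subset of
$\partial\Omega$. We study the system
\begin{equation}\label{eq.main}
\left\{
\begin{aligned}
\partial_t u+(u\cdot\nabla)u-\Delta u+\nabla p&=0, &\quad \dv u&=0
 &&\quad\text{in }\Omega,\\
u\cdot n&=0, & N(u)&=0 &&\quad\text{on }\partial\Omega\setminus\Gamma,
\end{aligned}
\right.
\end{equation}
where
\[
N(u):=[D(u)n+Mu]_{\tan},\qquad
D(u):=\tfrac12\big(\nabla u+(\nabla u)^T\big),\qquad
[f]_{\tan}:=f-(f\cdot n)n,
\]
and $(\nabla u)_{ij}=\partial_ju_i$. The friction matrix $M(x)$ is smooth. It
need not be symmetric or have a sign. Nothing is prescribed on $\Gamma$, where
the traces of the solution play the role of the control.

\subsection{Controllability problem and main results}

Let $\Lg$ be the closure in $L^2(\Omega)$ of the smooth divergence free fields
on $\bar\Omega$ that are tangent to $\partial\Omega\setminus\Gamma$. The
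notions of solution in the next two statements are defined in
paragraph~\ref{par.weak}.

\begin{theorem}\label{thm.boundary}
Let $\Gamma$ be any non-empty open subset of $\partial\Omega$, let $T>0$ and
$u_*\in\Lg$. System~\eqref{eq.main} has a weak trajectory
$u\in C^0_w([0,T];\Lg)\cap L^2((0,T);H^1(\Omega))$ with $u(0)=u_*$ and
$u(T)=0$. Moreover, given any admissible extension of $u_*$, one can take for
$u$ a weak controlled trajectory issued from this extension.
\end{theorem}

When $\Gamma$ meets every connected component of $\partial\Omega$, this is the
main result of Coron, Marbach and Sueur~\cite[Theorem~1]{CMS}. Whether that
hypothesis can be dropped is one of the questions listed at the end of their
paper. They work with weak controlled trajectories, whose definition takes an
admissible extension of $u_*$ for granted. The first assertion of
Theorem~\ref{thm.boundary} also covers the data that have no such extension
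(see Remark~\ref{rem.cusp}).

We deduce Theorem~\ref{thm.boundary} from a result on interior controls. In a
smooth bounded connected domain $\Om\subset\R^d$, consider
\begin{equation}\label{eq.ext}
\left\{
\begin{aligned}
\partial_t u+(u\cdot\nabla)u-\Delta u+\nabla p&=\xi, &\quad \dv u&=\sigma
 &&\quad\text{in }\Om,\\
u\cdot n&=0, & N(u)&=0 &&\quad\text{on }\partial\Om,
\end{aligned}
\right.
\end{equation}
where $\sigma=0$ unless otherwise stated. Let $H$ be the space of divergence
free fields in $L^2(\Om)$ that are tangent to $\partial\Om$, and set
\[
\mathcal U_T:=H^1((0,T);L^2(\Om))\cap C^0([0,T];H^1(\Om)).
\]

\begin{theorem}\label{thm.interior}
Let $\omega\subset\Om$ be any non-empty open set, let $T>0$ and $u_*\in H$.
There exist a force $\xi\in\mathcal U_T$, supported in $\omega$ and vanishing
near $t=0$, and a Leray solution of~\eqref{eq.ext} with $u(0)=u_*$ and
$u(T)=0$.
\end{theorem}

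\subsection{Earlier work}

\subsubsection{Local results}

For small data, null controllability follows from Carleman estimates. This is
due to Imanuvilov~\cite{Imanuvilov} for the no-slip condition (see
also~\cite{FCGIP}) and to Guerrero~\cite{Guerrero} for Navier conditions. As
in~\cite{CMS}, our last step is an application of Guerrero's theorem. It is
the only controllability result that we use without proof.

\subsubsection{Global results}

The question for large data goes back to J.-L.~Lions~\cite{Lions}. The usual
approach is Coron's return method, which gives the controllability of the
Euler equation~\cite{CoronEuler,Glass}. It carries over to Navier-Stokes when
there is no boundary layer~\cite{CoronFursikov,FursikovImanuvilov,Chapouly}.
With Navier conditions in 2D, Coron~\cite{CoronNS} obtained approximate
controllability from an arbitrary control region, but in a norm too weak for a
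local theorem to apply.

This obstacle was overcome in~\cite{CMS} (see also the account in~\cite{CMSp})
by combining the boundary layer expansion of Iftimie and Sueur~\cite{IS} with
Marbach's well-prepared dissipation method~\cite{Marbach}. There, an additional
control is carried along the whole wall by the flow. It cancels several moments
of the layer, which then decays quickly. The scheme has since been adapted to
smooth solutions~\cite{LSZ} and to coupled systems~\cite{CFLMS,RW,TY}.

\subsection{The round trip method}

As in~\cite{CoronNS,CMS}, we drive the fluid with a potential flow of size
$1/\eps$ during a time $\eps$. This creates a layer of amplitude $\eps^{-1/2}$
and thickness $\eps^{1/2}$, which is large in $L^2$. We require the flow to
retrace its own path, and we use three observations.

\begin{enumerate}
\item \textbf{The layer needs no control.} Along each trajectory, the integral
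of the layer across its thickness solves an ordinary differential equation
whose right-hand side is linear in the reference velocity. After the round trip
this integral is back to zero. The amplitude at time $t\gg\eps$ is then
$\eps t^{-3/2}$ instead of $t^{-1/2}$, and this suffices. The primitive of the
profile also serves as a stream function, so all errors can be bounded
pointwise.

\item \textbf{The linearized Euler equation is solved by a formula.} Modulo
gradients it is a transport equation without pressure. We never pass to the
vorticity, so the dimension and the topology play no role.

\item \textbf{The wall need not be flushed.} Over the round trip, the free
linearized evolution is the identity. What we leave untouched is not amplified,
so it is enough to cancel a compactly supported approximation of $u_*$. Only
interior particles have to visit the control region.
\end{enumerate}

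Several ingredients are borrowed. Potential flows that take particles to the
control region and back come from~\cite{CoronEuler,CoronNS,Glass}. Approximate
controllability of the 2D Euler equation with an uncontrolled boundary
component is studied in~\cite{CoronEuler,GlassAdd}. The profile equation and
the energy estimate for the remainder come from~\cite{IS}. The idea of letting
a layer with vanishing moments dissipate, and the final regularization and
local steps, come from~\cite{Marbach,CMS}. In a rectangle, with a uniform base
flow, Coron, Marbach, Sueur and Zhang~\cite{CMSZ} already obtain vanishing
moments from the time profile of that flow. The first observation is an
instance of the mechanism behind Purcell's scallop theorem~\cite{Purcell}, and
the second uses the impulse variable of Kuz'min and
Oseledets~\cite{Kuzmin,Oseledets}.

\subsection{Plan of the paper}

\begin{itemize}
\item Section~\ref{sec.euler} fixes the notions of solution and builds the
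reference flow and the first-order control.
\item Section~\ref{sec.layer} solves the boundary layer equation.
\item Section~\ref{sec.remainder} estimates the remainder and proves
approximate controllability.
\item Section~\ref{sec.end} completes the proofs of Theorems~\ref{thm.interior}
and~\ref{thm.boundary}.
\end{itemize}

% =============================================================================
\section{Weak solutions and inviscid controls}\label{sec.euler}
% =============================================================================

\subsection{Leray solutions and weak controlled trajectories}\label{par.weak}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the inner product of
$L^2(\Om)$. The space $H$ is the orthogonal complement of the gradients. It is
also the closure of the space $\mathcal D$ of smooth compactly supported
divergence free fields. Let $\PP$ be the orthogonal projector on $H$, let
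$V:=H\cap H^1(\Om)$, and set
\[
a(u,\phi):=2\int_\Om D(u):D(\phi)+2\int_{\partial\Om}Mu\cdot\phi .
\]
For $\phi\in V$ and $u$ smooth and divergence free, Green's formula and the
trace and Korn inequalities give, with $c_0>0$,
\begin{gather}
a(u,\phi)=-(\Delta u,\phi)+2\int_{\partial\Om}N(u)\cdot\phi,\label{eq.green}\\
\|\phi\|_{L^2(\partial\Om)}^2\le C\|\phi\|\,\|\phi\|_{H^1},\qquad
a(\phi,\phi)\ge c_0\|\phi\|_{H^1}^2-C\|\phi\|^2 .\label{eq.garding}
\end{gather}

\begin{definition}
A \emph{Leray solution} of~\eqref{eq.ext} is a field
$u\in C^0_w([0,T];H)\cap L^2((0,T);V)$ such that
\begin{equation}\label{eq.weak}
\frac{\mathrm d}{\mathrm dt}(u,\phi)+a(u,\phi)+((u\cdot\nabla)u,\phi)=(\xi,\phi)
\end{equation}
for all $\phi\in V$ and such that, for $\tau=0$ and almost every $\tau>0$, and
for all $t\ge\tau$,
\begin{equation}\label{eq.energy}
\tfrac12\|u(t)\|^2+\int_\tau^ta(u,u)\le\tfrac12\|u(\tau)\|^2+\int_\tau^t(\xi,u).
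\end{equation}
If $\sigma$ is smooth and non-zero, we keep~\eqref{eq.weak} and subtract from
$u$ a smooth tangent field with divergence $\sigma$. The difference must lie in
the above space and satisfy the energy inequality of its own equation.
\end{definition}

Galerkin's method provides a Leray solution for every $u_*\in H$ and
$\xi\in L^2((0,T)\times\Om)$ (see~\cite[Section~3]{IS}). Leray solutions can be
stopped at any time and concatenated.

An \emph{extension} of $\Omega$ is a smooth bounded connected domain
$\Om\supset\Omega$ with $\partial\Omega\setminus\Gamma\subset\partial\Om$ and
$\Om\setminus\bar\Omega\ne\emptyset$. One obtains an extension by pushing
$\partial\Omega$ outwards near a point of $\Gamma$. We always extend $M$
smoothly to $\bar\Om$. An \emph{admissible extension} of $u_*\in\Lg$ is a field
in $L^2(\Om)$, equal to $u_*$ in $\Omega$ and tangent to $\partial\Om$, whose
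divergence is smooth and supported in $\bar\Om\setminus\bar\Omega$.

\begin{definition}\label{def.traj}
Let $u\in C^0_w([0,T];\Lg)\cap L^2((0,T);H^1(\Omega))$.
\begin{itemize}
\item We call $u$ a \emph{weak trajectory} of~\eqref{eq.main}
if~\eqref{eq.weak}, written in $\Omega$ with $\xi=0$, holds for all
$\phi\in V(\Omega)$ that vanish on $\Gamma$.
\item Following~\cite[Definition~1]{CMS}, we call $u$ a \emph{weak controlled
trajectory} if it is the restriction to $\Omega$ of a Leray solution
of~\eqref{eq.ext} issued from an admissible extension of $u(0)$. Here
$\xi\in\mathcal U_T$, $\sigma$ is smooth, and both are supported in
$\bar\Om\setminus\bar\Omega$.
\end{itemize}
\end{definition}

A weak controlled trajectory is a weak trajectory, since the test fields of the
first notion belong to $V(\Om)$ once extended by zero.

\begin{remark}\label{rem.cusp}
An admissible extension need not exist. Let $d=2$ and suppose that, near the
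origin, $\Omega=\{x_2>0\}$ and $\Gamma=\{x_2=0,\ x_1>0\}$. Any smooth extension
is locally $\{x_2>-h(x_1)\}$ with $0\le h(r)\le C|r|^3$. If $\chi$ is a cut-off
equal to $1$ near the origin, then $u_*=\nabla^\perp(\chi\max(x_1,0))$ belongs
to $\Lg$. An admissible extension would carry a flux of size $r+o(r)$ through
the segment $\{r\}\times(-h(r),0)$. Since $r^2/h(r)$ is not integrable at $0$,
it could not be in $L^2$.
\end{remark}

The core of the paper is the following statement, proved in
paragraph~\ref{par.approx}.

\begin{proposition}\label{prop.approx}
Let $u_*\in H$ and $T,\delta>0$. There exist
$\xi\in C^\infty_c((0,T)\times\omega)$ and a Leray solution of~\eqref{eq.ext}
with $u(0)=u_*$ and $\|u(T)\|\le\delta$.
\end{proposition}

\subsection{A reversible reference flow}

Fix an open ball $\omega_0$ with $\bar\omega_0\subset\omega$ and let
$\mathcal E:=\{\PP b;\ b\in C^\infty_c(\omega_0;\R^d)\}$. The field $\PP b$ is
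smooth on $\bar\Om$ and tangent to $\partial\Om$. Outside the support of $b$,
it is the gradient of a harmonic function.

\begin{lemma}\label{lem.span}
For every $x\in\Om$, we have $\{e(x);\ e\in\mathcal E\}=\R^d$.
\end{lemma}

\begin{proof}
Let $\nu\in\R^d$ be orthogonal to this subspace. Choose a closed ball
$S\subset\Om$ centered at $x$ and an open ball $\omega_1\subset\omega_0$
disjoint from $S$. Let $\rho$ be smooth, radial about $x$, supported in $S$ and
of integral one. Write $\PP(\rho\nu)=\rho\nu-\nabla h$. For
$b\in C^\infty_c(\omega_1;\R^d)$, the mean value property gives
\[
0=\nu\cdot\PP b(x)=(\rho\nu,\PP b)=(\PP(\rho\nu),b)=-(\nabla h,b).
\]
So $h$ is constant on $\omega_1$. It is harmonic on the connected set
$\Om\setminus S$, hence constant there, and therefore $\int_\Om\nabla h=0$.
Also $\int_\Om\PP(\rho\nu)=0$, because constant fields are gradients. Hence
$\nu=\int_\Om\rho\nu=0$.
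\end{proof}

The letter $s$ will denote the fast time $t/\eps$. Given a tangent field
$u^0(s,x)$, let $\Phi$ be its flow: $\partial_s\Phi=u^0(s,\Phi)$ and
$\Phi(0,y)=y$.

\begin{lemma}\label{lem.flow}
Let $K\subset\Om$ be compact. There exists
$b\in C^\infty_c((0,1)\times\omega_0;\R^d)$ such that $u^0:=\PP b$ satisfies
\begin{gather}
u^0(1-s,x)=-u^0(s,x),\label{eq.odd}\\
\forall y\in K,\ \exists s\in(0,1),\quad\Phi(s,y)\in\omega_0.\label{eq.visit}
\end{gather}
\end{lemma}

\begin{proof}
Let $\exp(e)$ be the time-one map of $e\in\mathcal E$. Since
$\exp(e)^{-1}=\exp(-e)$, the finite products of such maps form a group
$\mathcal G$. Given $x\in\Om$, Lemma~\ref{lem.span} provides
$e_1,\dots,e_d\in\mathcal E$ whose values at $x$ form a basis. The map
$\alpha\mapsto\exp(\sum_i\alpha_ie_i)(x)$ is then a local diffeomorphism at
$0\in\R^d$. So the orbits of $\mathcal G$ in $\Om$ are open, and $\Om$, being
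connected, is a single orbit. By compactness, there are
$g_1,\dots,g_L\in\mathcal G$ with $K\subset\bigcup_lg_l^{-1}(\omega_0)$.

Write each of $g_1,\ g_2g_1^{-1},\dots,\ g_Lg_{L-1}^{-1}$ as a product of maps
$\exp(e)$. Run the corresponding fields in turn on disjoint subintervals of
$(0,1/2)$, each multiplied by a bump function of $s$ of integral one. The
resulting flow passes through $g_1,\dots,g_L$, which gives~\eqref{eq.visit}.
Extend $b$ to $(1/2,1)$ by $b(1-s)=-b(s)$.
\end{proof}

We extend $b$ and $u^0$ by zero for $s\ge1$. Property~\eqref{eq.odd} is used
only through the following fact.

\begin{lemma}\label{lem.reverse}
Let $F$ be smooth with $F(1-s,Y)=-F(s,Y)$. Every solution of $Y'=F(s,Y)$ on
$[0,1]$ satisfies $Y(1)=Y(0)$.
\end{lemma}

\begin{proof}
The functions $Y(s)$ and $Y(1-s)$ solve the same equation and agree at $s=1/2$.
\end{proof}

In particular, $\Phi(s,\cdot)$ is the identity for $s\ge1$.

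\subsection{Control of the transported impulse}

Set $\mathcal Lm:=\partial_sm+(u^0\cdot\nabla)m+(\nabla u^0)^Tm$. For any
smooth field $m$ and any smooth function $h$, the chain rule gives
\begin{equation}\label{eq.lie}
\partial_s\big[(\nabla\Phi)^Tm(s,\Phi)\big]=(\nabla\Phi)^T(\mathcal Lm)(s,\Phi),
\qquad
\mathcal L\nabla h=\nabla(\partial_sh+u^0\cdot\nabla h).
\end{equation}

\begin{lemma}\label{lem.impulse}
Let $u_\sharp,f\in\mathcal D$, with $f$ supported in $K$. There exists a smooth
field $m$ on $\R_+\times\bar\Om$ such that $m(0)=u_\sharp$, $m(s)=u_\sharp+f$
for $s\ge1$, and $\mathcal Lm\in C^\infty_c((0,1)\times\omega_0)$.
\end{lemma}

\begin{proof}
By~\eqref{eq.visit} and compactness, there is a non-negative
$\eta\in C^\infty_c((0,1)\times\omega_0)$ such that
$I(s,y):=\int_0^s\eta(s',\Phi(s',y))\dd s'$ satisfies $I(1,y)>0$ on $K$. Define
$m$ by
\[
(\nabla\Phi(s,y))^T\,m(s,\Phi(s,y))=u_\sharp(y)+\frac{I(s,y)}{I(1,y)}f(y),
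\]
where the last term is zero outside $K$. By~\eqref{eq.lie}, $\mathcal Lm$
vanishes wherever $\eta$ does. The value for $s\ge1$ follows from
$\Phi(s,y)=y$.
\end{proof}

% =============================================================================
\section{The boundary layer and its dissipation}\label{sec.layer}
% =============================================================================

\subsection{Equation for the profile}

Let $\varphi\in C^\infty(\bar\Om)$ be positive in $\Om$ and equal to the
distance to $\partial\Om$ in a collar $\mathcal C$, that is, in a relatively
open neighborhood of $\partial\Om$. We extend the normal by
$n:=-\nabla\varphi$, so that $|n|=1$ in $\mathcal C$. This extends $N$ as well.
Since $u^0$ is tangent to $\partial\Om$, the function
$\lambda:=u^0\cdot\nabla\varphi/\varphi$ is smooth up to the boundary. Along a
trajectory of $u^0$, $\varphi$ therefore changes at most by a fixed factor. So
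we can fix a cut-off $\chi$, equal to $1$ on $\partial\Om$, such that the
trajectories meeting its support stay in a compact subset of $\mathcal C$.
Define
\begin{equation}\label{eq.coef}
g:=2\chi N(u^0),\qquad c:=(u^0\cdot\nabla)n-(\nabla u^0)^Tn,\qquad
Bv:=(v\cdot\nabla)u^0+(c\cdot v)n .
\end{equation}
The matrix $B$ is chosen so that
\begin{equation}\label{eq.nB}
n\cdot Bv=v\cdot(u^0\cdot\nabla)n\quad\text{in }\mathcal C .
\end{equation}
The coefficients $\lambda,g,c,B$ are linear in $u^0$. They are therefore odd
under $s\mapsto1-s$, and they vanish for $s\ge1$.

Profiles depend on $(s,x,z)\in\R_+\times\bar\Om\times\R_+$. When applied to a
profile, $\nabla$, $\Delta$ and $N$ act on $x$ only. With
$\mathcal T:=\partial_s+u^0\cdot\nabla+\lambda z\partial_z-\partial_z^2$, the
profile equation of~\cite{IS} reads
\begin{equation}\label{eq.v}
\mathcal Tv+Bv=0,\qquad\partial_zv|_{z=0}=g .
\end{equation}
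We look for $v$ in the form $v=\partial_z\Psi$. Since
$\partial_z\mathcal T=(\mathcal T+\lambda)\partial_z$, it is enough to solve
\begin{equation}\label{eq.psi}
\mathcal T\Psi+(B-\lambda)\Psi=0,\qquad\partial_z^2\Psi|_{z=0}=g .
\end{equation}

\subsection{Explicit solution and large time decay}

\begin{lemma}\label{lem.profile}
Equation~\eqref{eq.psi} has a smooth solution which vanishes at $s=0$, is
supported in $x$ in a compact subset of $\mathcal C$, and satisfies
$\Psi\cdot n=0$ and
\begin{gather}
\Psi(s,x,0)=0\quad\text{for }s\ge1,\label{eq.mean}\\
|\partial_s^i\partial_x^\alpha\partial_z^j\Psi|\le
C_{i,\alpha,j,p}\,(1+s)^{-1-i-j/2}\Big(1+\frac z{\sqrt{1+s}}\Big)^{-p}
\quad\text{for all }i,\alpha,j,p.\label{eq.decay}
\end{gather}
\end{lemma}

Identity~\eqref{eq.mean} says that $\int_0^\infty v\dd z=0$ after the round
trip.

\begin{proof}
\textbf{Integration along the flow.} For $y\in\bar\Om$, define a scalar
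$J(s,y)$, a matrix $R(s,y)$ and a vector $q(s,y)$ by
\begin{equation}\label{eq.ode}
\partial_sJ=\lambda J,\qquad\partial_sR=(\lambda-B)R,\qquad\partial_sq=R^{-1}g,
\qquad(J,R,q)|_{s=0}=(1,\mathrm{Id},0),
\end{equation}
with $\lambda,B,g$ evaluated at $(s,\Phi(s,y))$. Lemma~\ref{lem.reverse}
applies to the system satisfied by $(\Phi,J,R,q)$. Hence
\begin{equation}\label{eq.back}
\Phi=y,\qquad J=1,\qquad R=\mathrm{Id},\qquad q=0\qquad\text{for }s\ge1 .
\end{equation}
Introduce the new time $\kappa(s,y):=\int_0^sJ(s',y)^{-2}\dd s'$, which is
comparable to $s$, and write $q(s,y)=\tilde q(\kappa(s,y),y)$.
By~\eqref{eq.back}, the smooth function $\tilde q$ is supported in
$(0,\kappa_1)\times\bar\Om$ for some $\kappa_1$.

\textbf{Reduction to the heat equation.} Let $\Theta(\kappa,y,\zeta)$ be the
solution of $\partial_\kappa\Theta=\partial_\zeta^2\Theta$ on the half-line
$\zeta>0$, with zero initial value and Dirichlet value $\tilde q$ at $\zeta=0$:
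\begin{equation}\label{eq.theta}
\Theta(\kappa,y,\zeta)=\int_0^\infty\tilde q(\kappa-\tau,y)\,
\mathcal K\Big(\frac\zeta{\sqrt\tau}\Big)\frac{\mathrm d\tau}\tau
=\frac1{\sqrt\pi}\int_0^\infty\tilde q\Big(\kappa-\frac{\zeta^2}{r^2},y\Big)
e^{-r^2/4}\dd r,
\end{equation}
where $\mathcal K(r):=re^{-r^2/4}/(2\sqrt\pi)$. Define $\Psi$ by
\begin{equation}\label{eq.formula}
\Psi\big(s,\Phi(s,y),J(s,y)\zeta\big):=R(s,y)\,\Theta(\kappa(s,y),y,\zeta).
\end{equation}
Differentiating in $s$ at fixed $(y,\zeta)$ gives
\[
(\partial_s+u^0\cdot\nabla+\lambda z\partial_z)\Psi
=(\lambda-B)\Psi+J^{-2}R\,\partial_\kappa\Theta,
\qquad\text{while}\qquad
J^{-2}R\,\partial_\kappa\Theta=J^{-2}R\,\partial_\zeta^2\Theta=\partial_z^2\Psi .
\]
At $z=0$, the last quantity equals $R\,\partial_sq=g$. This
proves~\eqref{eq.psi}, and~\eqref{eq.mean} follows from~\eqref{eq.back}.

\textbf{Support and tangency.} If the trajectory of $y$ misses the support of
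$\chi$, then $q(\cdot,y)=0$ and $\Theta(\cdot,y,\cdot)=0$. Otherwise the
trajectory stays in a fixed compact subset of $\mathcal C$. In that
case~\eqref{eq.nB} gives $\partial_s(n(\Phi)\cdot R\nu)=\lambda\,n(\Phi)\cdot R\nu$
for every $\nu\in\R^d$, so $R$ maps $n(y)^\perp$ onto $n(\Phi)^\perp$. Since
$g\cdot n=0$, the vectors $q$ and $\Theta$ lie in $n(y)^\perp$. Hence
$\Psi\cdot n=0$.

\textbf{Decay.} We first check that $\Theta$ is smooth up to $\zeta=0$ and
satisfies~\eqref{eq.decay} in the variables $(\kappa,y,\zeta)$. For
$\kappa\le2\kappa_1$, use the second integral in~\eqref{eq.theta}. Derivatives
in $\kappa$ and $y$ fall on $\tilde q$. They are continuous up to $\zeta=0$ and
bounded by $C\int_{\zeta/\sqrt\kappa}^\infty e^{-r^2/4}\dd r$. Derivatives in
$\zeta$ reduce to these, because $\partial_\zeta^2\Theta=\partial_\kappa\Theta$
and $\partial_\zeta\Theta=-\int_\zeta^\infty\partial_\kappa\Theta$.

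For $\kappa\ge2\kappa_1$, use the first integral. Only
$\tau\in[\kappa-\kappa_1,\kappa]\subset[\kappa/2,\kappa]$ contributes. We let
the derivatives in $\kappa$ and $\zeta$ fall on the kernel. As $\mathcal K$ is
a Schwartz function,
\[
\big|\partial_\tau^i\partial_\zeta^j\big(\tau^{-1}\mathcal K(\zeta/\sqrt\tau)\big)\big|
\le C\tau^{-1-i-j/2}(1+\zeta/\sqrt\tau)^{-p},
\]
which gives the bound. It remains to pass from $\Theta$ to $\Psi$. For $s\le1$,
\eqref{eq.decay} only asks for rapid decay in $z$ of all derivatives, and the
change of variables~\eqref{eq.formula} preserves this. For $s\ge1$, we have
$\Psi(s,x,z)=\Theta(s-1+\kappa(1,x),x,z)$ by~\eqref{eq.back}.
\end{proof}

% =============================================================================
\section{Approximate solution and estimate of the remainder}\label{sec.remainder}
% =============================================================================

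In this section $u_\sharp,f\in\mathcal D$ are given, $u^0$ comes from
Lemma~\ref{lem.flow} with $K$ the support of $f$, and $m$ comes from
Lemma~\ref{lem.impulse}. We work in the original time $t\in[0,1]$, with
$0<\eps<1$.

\subsection{The approximate solution and the control}

For a profile $G$, set $\ev G(t,x):=G(t/\eps,x,\varphi(x)/\sqrt\eps)$. Then
\begin{equation}\label{eq.chain}
\partial_j\ev G=\ev{\partial_jG}-\eps^{-1/2}n_j\ev{\partial_zG}.
\end{equation}
Functions of $(s,x)$ are always evaluated at $s=t/\eps$. We define the layer
$W$ by
\[
W_i:=\sum_j\partial_j\ev{n_i\Psi_j-\Psi_in_j}.
\]
It is divergence free, being the divergence of an antisymmetric matrix. On the
support of $\Psi$ we have $|n|=1$ and $v\cdot n=0$, so~\eqref{eq.chain} gives
\begin{equation}\label{eq.W}
W=\eps^{-1/2}\ev v+\ev w,\qquad w_i:=\sum_j\partial_j(n_i\Psi_j-\Psi_in_j).
\end{equation}
The normal trace of $W$ is $w|_{z=0}\cdot n$. As a function of $(s,x)$, it does
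not depend on $\eps$. It has zero integral over $\partial\Om$, and it vanishes
for $s\ge1$ by~\eqref{eq.mean}. We can therefore set $u^1:=m-\nabla h$, where
$h(s,\cdot)$ is the solution with zero mean of
\[
\Delta h=\dv m\quad\text{in }\Om,\qquad
\partial_nh=(m+w|_{z=0})\cdot n\quad\text{on }\partial\Om .
\]
The field $u^1(s,x)$ is smooth and independent of $\eps$. It satisfies
$u^1(0)=u_\sharp$ and $u^1(s)=u_\sharp+f$ for $s\ge1$. Our approximate solution
is
\begin{equation}\label{eq.ua}
\ua:=\eps^{-1}u^0+u^1+W .
\end{equation}
It is smooth, divergence free and tangent to $\partial\Om$, and
$\ua(0)=u_\sharp$.

Let $Z:=\nabla u^0-(\nabla u^0)^T=\nabla b-(\nabla b)^T$. Both $Z$ and
$\Delta u^0=\dv Z$ vanish outside the support of $b$. Our control is
\begin{equation}\label{eq.xi}
\xi^\eps:=\eps^{-2}(\partial_sb+Zu^0)+\eps^{-1}(\mathcal Lm+Zu^1-\Delta u^0),
\end{equation}
and it belongs to $C^\infty_c((0,\eps)\times\omega_0)$.

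\subsection{Size of the error terms}

The thickness of the layer at time $t$ is $\ell:=\sqrt{\eps+t}$. Set
\[
E_k:=\eps\,\ell^{-k}\,(1+\varphi/\ell)^{-1}.
\]
We write $X=O(Y)$ if $|X|\le CY$ with $C$ independent of $\eps$, $t$ and $x$.
Note that $E_k=O(E_{k+1})$, $E_2\le1$ and $E_3^2=E_2E_4$.

\begin{lemma}\label{lem.error}
We have $W=O(E_3)$ and $\nabla W=O(E_4)$, with constants that do not depend on
$u_\sharp$. Moreover, for some smooth function $p^{\mathrm a}$,
\begin{align}
F:=\partial_t\ua+(\ua\cdot\nabla)\ua-\Delta\ua+\nabla p^{\mathrm a}-\xi^\eps
&=O(1+E_4)&&\text{in }\Om,\label{eq.F}\\
N(\ua)&=O(1+E_3)&&\text{on }\partial\Om.\label{eq.N}
\end{align}
\end{lemma}

\begin{proof}
We have $1+s=\ell^2/\eps$ and $z/\sqrt{1+s}=\varphi/\ell$.
Hence~\eqref{eq.decay} gives the first of two rules:
\begin{equation}\label{eq.rule1}
\eps^{-i-j/2}\ev{\partial_s^i\partial_x^\alpha\partial_z^jG}=O(E_{2+2i+j})
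\qquad\text{for }G=\Psi\text{ and }G=w .
\end{equation}
The second follows from $\eps\le\ell^2\le2\eps$ for $s\le1$:
\begin{equation}\label{eq.rule2}
\eps^{-1}\ev G=O(E_4)\qquad
\text{if $G=0$ for $s\ge1$ and $|G|\le C(1+z)^{-1}$}.
\end{equation}
The bounds on $W$ and $\nabla W$ follow from~\eqref{eq.chain}, \eqref{eq.W}
and~\eqref{eq.rule1}. Their constants involve only $\Psi$, which is built from
$u^0$ alone.

Let $\Lambda X:=\partial_tX+\eps^{-1}\big((u^0\cdot\nabla)X+(X\cdot\nabla)u^0\big)-\Delta X$.
Expanding~\eqref{eq.ua}, we find
\begin{align*}
\partial_t\ua+(\ua\cdot\nabla)\ua-\Delta\ua
={}&\eps^{-2}\big(\partial_su^0+(u^0\cdot\nabla)u^0\big)
+\eps^{-1}\big(\mathcal Lu^1+Zu^1-\Delta u^0\big)\\
&+\Lambda W+\big((u^1+W)\cdot\nabla\big)(u^1+W)-\Delta u^1 .
\end{align*}

\textbf{Interior terms.} The first line equals $\xi^\eps$ up to a gradient.
Indeed, $u^0-b$ is a gradient,
$(u^0\cdot\nabla)u^0=Zu^0+\frac12\nabla|u^0|^2$, and
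$\mathcal Lu^1-\mathcal Lm$ is a gradient by~\eqref{eq.lie}.

\textbf{Linear layer terms.} For a profile $G$ supported in $\mathcal C$,
formula~\eqref{eq.chain} gives
\[
\Lambda\ev G=\eps^{-1}\ev{\mathcal TG+(G\cdot\nabla)u^0}
+\eps^{-1/2}\ev{2(n\cdot\nabla)\partial_zG-(\Delta\varphi)\,\partial_zG}
-\ev{\Delta G}.
\]
For $G=w$, every term is $O(E_4)$: use~\eqref{eq.rule2} for those containing
$u^0$ or $\lambda$, and~\eqref{eq.rule1} for the others. For $G=\eps^{-1/2}v$,
the last two terms are $O(E_4)$ by~\eqref{eq.rule1}. By~\eqref{eq.coef},
\eqref{eq.v} and~\eqref{eq.chain}, the first one equals
\[
-\eps^{-3/2}\ev{c\cdot v}\,n
=\eps^{-1}\nabla\ev{c\cdot\Psi}-\eps^{-1}\ev{\nabla(c\cdot\Psi)} .
\]
By~\eqref{eq.rule2}, this is a gradient plus $O(E_4)$.

\textbf{Remaining terms.} The field $u^1$ and its derivatives are bounded, so
the remaining terms containing $u^1$ are $O(1+E_4)$. In $(W\cdot\nabla)W$, the
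derivative in $z$ is multiplied by $W\cdot n=\ev{w\cdot n}=O(E_2)$. Hence
$(W\cdot\nabla)W=O(E_3^2+E_2E_4)=O(E_4)$. This proves~\eqref{eq.F}.

\textbf{Boundary condition.} On $\partial\Om$, formula~\eqref{eq.chain} gives
$N(\ev G)=\ev{N(G)}-\frac12\eps^{-1/2}[\ev{\partial_zG}]_{\tan}$.
By~\eqref{eq.v} and~\eqref{eq.rule1}, we get $N(W)=-g/(2\eps)+O(E_3)$. The
first term cancels $N(\eps^{-1}u^0)=g/(2\eps)$, and $N(u^1)=O(1)$. This
proves~\eqref{eq.N}.
\end{proof}

Since $\int_\Om(1+\varphi/\ell)^{-2}\le C\ell$, we have
$\|E_k\|\le C\eps\,\ell^{1/2-k}$. Lemma~\ref{lem.error} then yields, on the
time interval $[0,\sqrt\eps]$,
\begin{align}
\int_0^{\sqrt\eps}\Big(\|F\|+\|N(\ua)\|_{L^2(\partial\Om)}^{4/3}\Big)
&\le C\sqrt\eps+C\int_0^\infty\Big(\frac\eps{(\eps+t)^{7/4}}
+\frac{\eps^{4/3}}{(\eps+t)^2}\Big)\dd t\le C\eps^{1/4},\label{eq.b1}\\
\int_0^{\sqrt\eps}\|\nabla\ua\|_{L^\infty}
&\le\int_0^1\|\nabla u^0\|_{L^\infty}\dd s+C\sqrt\eps
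+\int_0^{\sqrt\eps}\|\nabla W\|_{L^\infty}\le C_0+C\sqrt\eps,\label{eq.b2}\\
\|\ua(\sqrt\eps)-u_\sharp-f\|&=\|W(\sqrt\eps)\|
\le C\eps\,(\eps+\sqrt\eps)^{-5/4}\le C\eps^{3/8}.\label{eq.b3}
\end{align}
In~\eqref{eq.b2} we used $\int_0^\infty\eps(\eps+t)^{-2}\dd t=1$. The constant
$C_0$ depends on $u^0$ but \emph{not} on $u_\sharp$.

\subsection{Energy estimate and approximate controllability}\label{par.approx}

\begin{proof}[Proof of Proposition~\ref{prop.approx}]
Let $u$ be a Leray solution on $[0,\sqrt\eps]$ with initial value $u_*$ and
force $\xi^\eps$, and let $r:=u-\ua$. We combine three relations: the energy
inequality~\eqref{eq.energy}, the identity~\eqref{eq.weak} tested against the
smooth field $\ua$, and the definition of $F$ tested against $r$
using~\eqref{eq.green}. This gives
\[
\tfrac12\|r(t)\|^2+\int_0^ta(r,r)\le\tfrac12\|r(0)\|^2
-\int_0^t\Big(((r\cdot\nabla)\ua,r)+(F,r)+2\int_{\partial\Om}N(\ua)\cdot r\Big).
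\]
No symmetry of $a$ is needed here. By~\eqref{eq.garding} and Young's
inequality, the boundary integral is at most
\[
C\|N(\ua)\|_{L^2(\partial\Om)}\|r\|^{1/2}\|r\|_{H^1}^{1/2}
\le c_0\|r\|_{H^1}^2+C\|N(\ua)\|_{L^2(\partial\Om)}^{4/3}\|r\|^{2/3}.
\]
Bound $\|r\|$ and $\|r\|^{2/3}$ by $1+\|r\|^2$. With
$\mu:=C\big(\|F\|+\|N(\ua)\|_{L^2(\partial\Om)}^{4/3}\big)$, Gr\"onwall's lemma
gives
\[
\|r(t)\|^2\le\Big(\|u_*-u_\sharp\|^2+\int_0^t\mu\Big)
\exp\int_0^t\big(C+2\|\nabla\ua\|_{L^\infty}+\mu\big).
\]
Together with \eqref{eq.b1}--\eqref{eq.b3}, this shows that
\begin{equation}\label{eq.final}
\limsup_{\eps\to0}\|u(\sqrt\eps)-u_*-f\|\le(1+e^{C_0})\,\|u_*-u_\sharp\| .
\end{equation}
Given $\delta'>0$, we now choose the parameters in the following order.
\begin{itemize}
\item Choose $f\in\mathcal D$ with $\|u_*+f\|\le\delta'$. This fixes $u^0$ and
$C_0$.
\item Choose $u_\sharp\in\mathcal D$ with
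$(1+e^{C_0})\|u_*-u_\sharp\|\le\delta'$.
\item Choose $\eps$ so small that $\sqrt\eps<T$ and
$\|u(\sqrt\eps)\|\le3\delta'$.
\end{itemize}
On $[\sqrt\eps,T]$, continue with a Leray solution without force.
By~\eqref{eq.garding} and~\eqref{eq.energy}, $\|u(T)\|\le3e^{CT}\delta'$, where
$C$ depends only on $\Om$ and $M$. This is at most $\delta$ if $\delta'$ is
small enough.
\end{proof}

% =============================================================================
\section{Proofs of the main results}\label{sec.end}
% =============================================================================

\subsection{Regularization and local controllability}

We use Guerrero's theorem in the same form as~\cite{CMS}.

\begin{theorem}[Guerrero~\cite{Guerrero}]\label{thm.local}
Let $\omega\subset\Om$ be a non-empty open set and $T>0$. There exists
$\delta_T>0$ with the following property. If $u_*\in H^3(\Om)\cap V$ satisfies
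$N(u_*)=0$ on $\partial\Om$ and $\|u_*\|_{H^3}\le\delta_T$, then there is a
force $\xi\in\mathcal U_T$ supported in $\omega$ for which~\eqref{eq.ext} has a
strong solution with $u(0)=u_*$ and $u(T)=0$.
\end{theorem}

\begin{remark}\label{rem.local}
Guerrero allows nonlinear friction laws, which he reduces by a fixed point
argument to a linear law with a variable matrix. In our case this matrix is
simply $M$. His controls carry a Carleman weight which vanishes at the initial
time, so we may take $\xi(0)=0$. This last point serves only to keep the force
in $\mathcal U_T$ across the time at which the local control is switched on, a
junction that also occurs in~\cite{CMS}.
\end{remark}

To pass from $L^2$ to $H^3$ we use the classical smoothing of small solutions.
We include a proof, by the Fujita--Kato iteration~\cite{FK} in complex time,
because $M$ is not symmetric.

\begin{lemma}\label{lem.smooth}
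Let $T,\delta>0$. If $u_*\in H$ is small enough in $L^2$, there is a Leray
solution on $[0,T]$ with $\xi=0$ and $u(0)=u_*$ such that
$\|u(T)\|_{H^3}\le\delta$ and $N(u(T))=0$.
\end{lemma}

\begin{proof}
Take any Leray solution. By~\eqref{eq.garding} and~\eqref{eq.energy}, there is
$t_0\in(0,T/2)$ such that $u_0:=u(t_0)$ satisfies $\|u_0\|_V\le C\|u_*\|$. We
stop at $t_0$, take it as the new origin of time, and continue as follows.

Let $A:V\to V'$ be the operator of the form $a$, with complexified spaces.
By~\eqref{eq.garding}, $-A$ generates an analytic semigroup on $V'$. On some
sector $\Sigma=\{0<|t|<2T,\ |\arg t|<\vartheta\}$ it satisfies
\[
\|e^{-tA}\|_{V\to V}+|t|^{1/2}\|e^{-tA}\|_{V'\to H}+|t|\,\|e^{-tA}\|_{V'\to V}\le C,
\]
and the same holds for $A^*$ (see~\cite[Section~3.6]{Tanabe}). Define
$\mathcal B(u,\tilde u)\in V'$ by $\phi\mapsto((u\cdot\nabla)\tilde u,\phi)$.
This quantity is bounded by
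$C\|u\|_V\|\tilde u\|_V\|\phi\|^{1/2}\|\phi\|_V^{1/2}$. By duality,
$\|e^{-tA}\mathcal B(u,\tilde u)\|_V\le C|t|^{-3/4}\|u\|_V\|\tilde u\|_V$. So,
for small $u_0$, the map
\[
u\longmapsto e^{-tA}u_0-t\int_0^1e^{-(1-\rho)tA}\,
\mathcal B\big(u(\rho t),u(\rho t)\big)\dd\rho
\]
is a contraction on a ball of radius $C\|u_0\|_V$ in the space of bounded
holomorphic functions from $\Sigma$ to $V$. For real times, its fixed point is
a real solution of~\eqref{eq.weak} with $u\in L^\infty(V)$ and
$\partial_tu\in L^\infty(V')$, hence a Leray solution. At time
$T-t_0\in[T/2,T]$, Cauchy's formula gives
$\|u\|_V+\|\partial_tu\|_V\le C\|u_*\|$.

At that time, $u$ solves the stationary Stokes problem with Navier conditions
and right-hand side $-\partial_tu-(u\cdot\nabla)u$. For this problem, a
right-hand side in $H^k$, $k=0,1$, gives $u\in H^{k+2}$ and $N(u)=0$, with the
corresponding estimate (see~\cite{SS,BdV}; the friction term is of lower
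order). By interpolation with the Lax--Milgram estimate, a right-hand side in
$L^{3/2}\subset(H^{1/2})'$ gives $u\in H^{3/2}$. We thus obtain successively
\[
(u\cdot\nabla)u\in L^{3/2},\quad u\in H^{3/2},\quad
(u\cdot\nabla)u\in L^2,\quad u\in H^2,\quad
(u\cdot\nabla)u\in H^1,\quad u\in H^3,
\]
and each of these norms is at most $C\|u_*\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.interior}]
Divide $[0,T]$ into three equal intervals. On the first one,
Proposition~\ref{prop.approx} makes the state as small as we wish in $L^2$. On
the second one, Lemma~\ref{lem.smooth} leads without force to a state that
satisfies the assumptions of Theorem~\ref{thm.local} for the time $T/3$. On the
third one, that theorem brings the state to zero. The concatenation is a Leray
solution, and its force lies in $\mathcal U_T$ by Remark~\ref{rem.local}.
\end{proof}

\subsection{Boundary controls}

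It remains to remove the flux of $u_*$ through $\Gamma$. We use the following
variant of Leray's construction, either in $\Omega$ or in $\Om$. Let
$u_\flat\in H^1$, and let $\beta(t)$ be smooth, equal to $1$ at the initial
time and to $0$ near the final time. For any initial value in $H$, there exists
$u_h\in C^0_w(H)\cap L^2(V)$, satisfying its energy inequality, such that
\begin{equation}\label{eq.lift}
u=\beta u_\flat+u_h
\end{equation}
solves~\eqref{eq.weak} with $\xi=0$. Indeed, when the Galerkin equations are
tested against $u_h$, the terms containing $u_\flat$ are bounded by
$C\big(\|u_h\|_{H^1}+\|u_h\|^{1/2}\|u_h\|_{H^1}^{3/2}\big)$, so they are
absorbed using~\eqref{eq.garding}. At the final time, $u$ belongs to $H$.

\begin{proof}[Proof of Theorem~\ref{thm.boundary}]
\textbf{Data with an admissible extension.} Denote the extension again by
$u_*$, and solve $\Delta\theta=\dv u_*$ in $\Om$ with $\partial_n\theta=0$. On
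$[0,T/2]$, use~\eqref{eq.lift} in $\Om$ with $u_\flat=\nabla\theta$ and
$u_h(0)=u_*-\nabla\theta\in H$. This is a Leray solution with the smooth source
$\sigma=\beta\dv u_*$. On $[T/2,T]$, apply Theorem~\ref{thm.interior} with a
ball $\omega$ whose closure lies in $\Om\setminus\bar\Omega$. The restrictions
to $\Omega$ of $\nabla\theta$ and of the elements of $\mathcal D$ are smooth,
divergence free and tangent to $\partial\Omega\setminus\Gamma$. Hence
$u|_\Omega\in C^0_w([0,T];\Lg)$, and $u|_\Omega$ is the required weak
controlled trajectory.

\textbf{General data.} Let $V_\gamma$ be the closure in $H^1(\Omega)$ of the
smooth fields that define $\Lg$. It contains $V(\Omega)$. Apply Galerkin's
method in $V_\gamma$, with the convection term written as
$\frac12((u\cdot\nabla)u,\phi)-\frac12((u\cdot\nabla)\phi,u)$, which vanishes
for $\phi=u$. This gives $u\in C^0_w(\Lg)\cap L^2(V_\gamma)$ with $u(0)=u_*$.
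The two forms of the convection term differ by
$\frac12\int_{\partial\Omega}(u\cdot n)(u\cdot\phi)$, which is zero when $\phi$
vanishes on $\Gamma$. So $u$ is a weak trajectory.

Stop it at a time $t_1<T/2$ at which $u(t_1)\in V_\gamma$. On $[t_1,T/2]$,
use~\eqref{eq.lift} in $\Omega$ with $u_\flat=u(t_1)$ and $u_h(t_1)=0$. The
state $u(T/2)$ lies in $H(\Omega)$, so its extension by zero is admissible. The
first case, applied on $[T/2,T]$, completes the proof.
\end{proof}

% =============================================================================
\section*{Perspectives}
% =============================================================================

\begin{itemize}
\item Estimate~\eqref{eq.final} holds for every $f\in\mathcal D$. It therefore
gives approximate controllability between any two states of $H$, in an
arbitrarily short time and with a smooth force supported in $\omega$.
\item The round trip cancels the mean of the layer but, in general, not its
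higher moments, which involve the irreversible time $\kappa$. It would be
interesting to know whether the smooth controlled solutions of~\cite{LSZ} can
be obtained from this single cancellation.
\item The argument says nothing about the no-slip condition of Lions' original
question. In that case the layer is as large as the reference flow, its
equation is nonlinear, and~\eqref{eq.b2} fails.
\end{itemize}

\end{document}
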